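\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\sc Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle\lambda\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}

\title[Homogenization with surface tension]
{Homogenization of the two-phase Navier-Stokes equations with surface tension}
\author{Claude}
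\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the macroscopic equations of a three-dimensional emulsion from the two-phase incompressible Navier-Stokes equations with surface tension. The $\e^{-3}$ drops are initially periodic, fill a fixed fraction of the volume, and move and deform with the flow. For well-prepared velocities of any size, we construct the solution on a time interval independent of $\e$. We prove that it converges, together with the shape of every drop, to the unique solution of a viscoelastic two-scale system whose stress is given by Batchelor's formula. For spherical drops and small data the result is global in time. The proof rests on an energy estimate for the Stokes problem with linearized mean-curvature forcing which is uniform in the number of drops.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the motion of an emulsion as the number of drops tends to infinity. Let $Q=(-\frac12,\frac12)^3$, let $\omega$ be a smooth domain with $\overline\omega\subset Q$ and connected boundary $\Gamma$, and let $1/\e$ be a positive integer. At time $t=0$ the drops occupy the subset $\Omega^\e(0)=\e(\omega+\Z^3)$ of the torus $\T^3=\R^3/\Z^3$. The unknowns are the region $\Omega^\e(t)$, the velocity $u^\e$, the pressure $p^\e$ and the flow map $X^\e$. They satisfy
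\begin{subequations}\label{ns}
\begin{gather}
\Omega^\e(t)=X^\e(t,\Omega^\e(0)),\qquad X^\e_t=u^\e(t,X^\e),\\
\rho\,(u^\e_t+u^\e\cdot\nabla u^\e)=\dv(\mu\Def u^\e-p^\e I),\quad \dv u^\e=0\quad\text{off }\partial\Omega^\e(t),\\
[\![u^\e]\!]=0,\qquad [\![\mu\Def u^\e-p^\e I]\!]\,n=\e\sigma Hn\quad\text{on }\partial\Omega^\e(t),\\
u^\e(0)=u_0^\e,\qquad X^\e(0)=\Id .
\end{gather}
\end{subequations}
The density $\rho$ and the viscosity $\mu$ take one pair of positive values in the drops and another outside. Further, $\Def u=\nabla u+\nabla u^T$, $n$ is the unit normal pointing out of the drops, $H=\dv n$, and $[\![\cdot]\!]$ is the outer value minus the inner value. The surface tension is $\e\sigma$ with $\sigma>0$. Since $H\sim1/\e$, this is the regime in which capillary and viscous stresses are comparable.

The expected limit is a single fluid of density $\bar\rho=\int_Q\rho$,
\begin{subequations}\label{limit}
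\begin{equation}\label{limit.a}
\bar\rho\,(u_t+u\cdot\nabla u)+\nabla\bar p=\dv\tau,\qquad\dv u=0,
\end{equation}
each particle of which carries a periodic emulsion. Let $X$ be the flow of $u$ and $M=\nabla X$. The emulsion at the particle $x$ has period lattice $M(t,x)\Z^3$ and one drop $\omega(t,x)$ per cell, with $\omega(0,x)=\omega$. It is transported by a velocity $\mathsf u(t,x,z)$ for which $\mathsf u-M_tM^{-1}z$ and the pressure $\mathsf p$ are periodic in $z$, and
\begin{equation}\label{limit.b}
\begin{gathered}
\dv_z(\mu\Def\mathsf u-\mathsf pI)=0,\qquad\dv_z\mathsf u=0,\\
[\![\mathsf u]\!]=0,\qquad[\![\mu\Def\mathsf u-\mathsf pI]\!]\,n=\sigma Hn .
\end{gathered}
\end{equation}
The system is closed by Batchelor's formula \cite{Ba}:
\begin{equation}\label{limit.c}
\tau(t,X(t,x))=\int_{\text{cell}}\mu\Def\mathsf u\,dz+\sigma\int_{\partial\omega(t,x)}(I-n\otimes n)\,dS .
\end{equation}
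\end{subequations}
The stress depends on the shape of the drop, and therefore on the history of the deformation.

For fixed $\e$, problems of the form (\ref{ns}) were solved by Denisova \cite{De} and by Pr\"uss and Simonett \cite{PS}. The stability of finitely many spherical drops is due to K\"ohne, Pr\"uss and Wilke \cite{KPW}. These results give no control of the existence time, or of the size of admissible perturbations, as the number of drops grows.

The rheology of emulsions goes back to Taylor \cite{Ta}, and to Oldroyd \cite{Ol}, who found that a mixture of two Newtonian liquids is viscoelastic. Periodic cell problems such as (\ref{limit.b}) are used to compute the stress of concentrated emulsions \cite{LH}. A formal two-scale model of this kind was derived for rigid particles by L\'evy and Sanchez-Palencia \cite{LS}.

The rigorous results known to us are of three kinds. Static problems, in which the configuration is given, were homogenized by Lipton and Vernescu \cite{LV} for drops and by Duerinckx and Gloria \cite{DG} for random suspensions of rigid particles; see \cite{BMT} for a dilute expansion with interfacial tension. Moving rigid particles have been treated at small volume fraction \cite{HS,Du}. Moving bubbles have been treated in one space dimension by Hillairet, Mathis and Seguin \cite{HMS}. To our knowledge, no limit equation has been justified in three dimensions for drops whose positions and shapes are unknowns of the problem.

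In this paper we prove that (\ref{ns}) converges to (\ref{limit}), with no restriction on the volume fraction, the shape of $\omega$, or the ratios of the densities and viscosities. Our starting point is the energy method of Coutand and Shkoller \cite{CS} for a single liquid body. We take two ideas from it. In Lagrangian variables, the linearized surface tension enters the energy estimate as a time derivative. Moreover, the error in the curvature loses no derivative if it is estimated through its time derivative. Both mechanisms act on each drop separately, and we show that they give estimates independent of $\e$.

Such estimates control only a mean square over the drops. To control every drop, we use that translations by $\e\Z^3$ commute with the linear problem, a device that we borrow from Moser and Struwe \cite{MS}. We also use Kaplan's half derivative in time \cite{Ka}, Solonnikov's fractional exponents \cite{So} at the scale of a drop, and periodic unfolding and two-scale convergence \cite{CDG,Ng,Al}.

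\section{The basic energy law}\label{s:energy}

Smooth solutions of (\ref{ns}) satisfy
\[
\frac{d}{dt}\Big[\frac12\int_{\T^3}\rho|u^\e|^2+\e\sigma|\partial\Omega^\e(t)|\Big]+\frac12\int_{\T^3}\mu|\Def u^\e|^2=0 .
\]
Since $\e|\partial\Omega^\e(0)|=|\Gamma|$, the surface energy survives in the limit. This law does not prevent drops from colliding or losing their regularity, and we use instead its linearized form.

Let $h$ be the capillary pressure on one drop and $\psi$ the normal velocity. To leading order $h_t=K\psi+b$, where $K$ is a positive elliptic operator of second order on $\Gamma$ and $b$ is an error. The rate of work of $h$ is then
\begin{equation}\label{work}
\int_\Gamma h\psi=\frac12\frac{d}{dt}\int_\Gamma hK^{-1}h-\int_\Gamma hK^{-1}b .
\end{equation}
The viscous stress controls $h$ in $H^{-1/2}(\Gamma)$, so the last term is harmless for $b\in H^{-3/2}(\Gamma)$. Thus $b$ may be as rough as two tangential derivatives of the velocity, which is the order of the nonlinear error. Finally, surface tension exerts no net force on a drop. We may therefore measure $\psi$ relative to the motion of the drop, and this removes all powers of $1/\e$.

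\section{Lagrangian formulation of the problem}

We write (\ref{ns}) and (\ref{limit}) as one system, indexed by $\e\in\{1,\frac12,\frac13,\dots\}\cup\{0\}$. Let $\Lambda_\e=\e\Z^3/\Z^3$ for $\e>0$ and $\Lambda_0=\T^3$, with the invariant probability measure $dx$. The variable $x\in\Lambda_\e$ labels the drops, and $y\in\R^3$ is the magnified position. From now on $\nabla$, $\dv$ and $\Def$ act on $y$ unless they are applied to a function of $x$ alone.

\begin{definition}
A \emph{field} is a function $q(x,y)$ such that $q(x,y+k)=q(x+\e k,y)$ for all $k\in\Z^3$. A \emph{surface function} is a function on $\Lambda_\e\times\Gamma$.

For $\e>0$, a \emph{velocity} is a vector-valued field $v$ with $v,\nabla v\in L^2$, and $Ev=\e v$. For $\e=0$, a velocity is an expression
\[
v=\nabla V(x)\,y+v'(x,y),\qquad Ev=V,
\]
where $V\in H^1(\T^3;\R^3)$ and $v'$ is a field with $\nabla v'\in L^2$, taken modulo functions of $x$.
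\end{definition}

For $\e>0$ a field is a function of $x+\e y\in\T^3$, and for $\e=0$ it is periodic in $y$. In both cases a field $w$ of class $H^1$ in $y$ is a velocity with $Ew=\e w$. We call a velocity \emph{constant} if its gradient vanishes. We regard $\rho$ and $\mu$ as periodic functions of $y$, and put
\[
(q,\phi)=\int_{\Lambda_\e}\int_Qq\cdot\bar\phi,\qquad (q,\phi)_\Gamma=\int_{\Lambda_\e}\int_\Gamma q\cdot\bar\phi,\qquad a(v,w)=(\mu\Def v,\nabla w).
\]
Fix $\varphi$, smooth with integral one and supported in a small closed ball inside $\omega$. Let $N$ be the outward normal to $\Gamma$, and set
\[
v^\circ=v-\int\varphi\,v\,dy,\qquad Bv=N\cdot v^\circ|_\Gamma .
\]

For $\e>0$, define $v$, $p$ and $\eta$ by
\[
Ev=u^\e(t,X^\e(t,x+\e y)),\qquad p=p^\e(t,X^\e(t,x+\e y)),\qquad\eta=y+\int_0^tv ,
\]
so that $X^\e(t,x+\e y)=x+\e\eta$. Let $A=\cof\nabla\eta$. On $\Gamma$ we have $n\,dS=AN\,dS_\Gamma$, and the curvature of $\eta(\Gamma)$ is
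\begin{equation}\label{H}
H(\eta)=-g^{\alpha\beta}\,n\cdot\partial_\alpha\partial_\beta\eta,\qquad g_{\alpha\beta}=\partial_\alpha\eta\cdot\partial_\beta\eta .
\end{equation}
Since $\int Hn\,dS=0$ on each drop, we may replace a test function $w$ by $w^\circ$ in the surface term. Then (\ref{ns}) becomes
\begin{subequations}\label{nsl}
\begin{gather}
\begin{split}
(\rho Ev_t,Ew)+\big(\mu(\nabla vA^T+A\nabla v^T)A-pA,\nabla w\big)\qquad\\
+\big((h+\ell\cdot N)AN,w^\circ\big)_\Gamma=0\quad\text{for all velocities }w,
\end{split}\label{nsl.a}\\
A:\nabla v=0,\qquad h=\sigma\Pi H(\eta),\qquad\nabla\eta=I+\int_0^t\nabla v,\qquad v(0)=v_0 ,\label{nsl.b}
\end{gather}
\end{subequations}
where $\Pi$ and $\ell$, together with an operator $K$, are chosen in one of two ways.

\smallskip
\emph{Case I: $\omega$ is arbitrary.} We take $\Pi=I$, $\ell=0$ and $K=\sigma(1-\Delta_\Gamma)$.

\smallskip
\emph{Case II: $\omega$ is a ball of radius $r_0$.} We let $\Pi$ be the projection onto spherical harmonics of degree at least two. The operator $K=-\sigma(\Delta_\Gamma+2r_0^{-2})$ is positive on the range of $\Pi$. On each drop, write $\sigma H(\eta)=h+\ell\cdot N+c$ with $\ell\in\R^3$ and $c\in\R$. The constant $c$ is absorbed into the pressure, because $(cAN,w^\circ)_\Gamma=(c1_\omega A,\nabla w)$. The identities $\int_\Gamma H(\eta)AN=\int_\Gamma AN=\int_\Gamma hN=0$ give
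\begin{equation}\label{ell}
\ell=-\Big(\int_\Gamma AN\otimes N\Big)^{-1}\int_\Gamma h(A-I)N ,
\end{equation}
and we take (\ref{ell}) as the definition of $\ell$ in (\ref{nsl}).

\smallskip
System (\ref{nsl}) also makes sense for $\e=0$. We show in Section \ref{s:euler} that it is then the Lagrangian form of (\ref{limit}).

It remains to specify the data. Let $f\in C^\infty(\T^3;\R^3)$ have mean zero, and let $h_0=\sigma\Pi H(\Id)$. We take for $v_0$ the Stokes velocity of the initial configuration under the force $f$:
\begin{equation}\label{data}
\begin{gathered}
a(v_0,w)-(p_0,\dv w)+(h_0,Bw)_\Gamma=(f(x+\e y),Ew)\quad\text{for all }w,\\
\dv v_0=0,\qquad\int_{\Lambda_\e}\int_Q\rho Ev_0=0,\qquad\int_{\Lambda_\e}\int_Qp_0=0 .
\end{gathered}
\end{equation}
For $\e>0$ we set $u_0^\e(x+\e y)=Ev_0$. We write $U_0=(v_0,p_0,h_0)$. The momentum $\iint\rho Ev$ is conserved by (\ref{nsl}), so all unknown velocities below have zero momentum. All pressures have mean zero.

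\section{Notation and preliminaries}

The letter $C$ denotes constants that do not depend on $\e$. Let $O$ be an open cube that contains $\overline Q$ and whose closure meets no translate $\overline\omega+k$ with $k\in\Z^3\setminus\{0\}$. For fields and for surface functions we put
\[
\|q\|_r^2=\int_{\Lambda_\e}\Big(\|q(x,\cdot)\|^2_{H^r(\omega)}+\|q(x,\cdot)\|^2_{H^r(O\setminus\overline\omega)}\Big)dx,\qquad
|h|_r^2=\int_{\Lambda_\e}\|h(x,\cdot)\|_{H^r(\Gamma)}^2\,dx .
\]
Different choices of $O$ give uniformly equivalent norms on fields. By the Poincar\'e and trace inequalities, $\|v^\circ\|_1+|Bv|_{1/2}\le C\|\nabla v\|_0$.

The macroscopic gradient of a scalar field is $\nabla_*q=\e^{-1}\nabla q$ if $\e>0$. If $\e=0$, it is defined only when $q=q(x)$, and then $\nabla_*q=\nabla_xq$. We put
\[
\|d\|_*=\sup\{|(d,q)|:\|\nabla_*q\|_0\le1\}.
\]

We use two classical facts about a bounded connected domain $G$; see \cite[Chapters III and IV]{Ga}. If $G$ is Lipschitz, then $\dv:H^1_0(G)\to L^2(G)$ has a bounded right inverse on functions of mean zero (Bogovskii). If $G$ is smooth, in $\R^3$ or in a torus, and $r=1,2$, then weak solutions of $-\Delta v+\nabla p=\phi$, $\dv v=d$ satisfy Cattabriga's estimate
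\begin{equation}\label{catt}
\|v\|_{H^{r+1}}+\|p\|_{H^r}\le C\big(\|\phi\|_{H^{r-1}}+\|d\|_{H^r}+\|v\|_{H^{r+1/2}(\partial G)}+\|p\|_{L^2}\big).
\end{equation}

\begin{lemma}\label{basic}
The following hold for every $\e\ge0$.

{\rm(i)} $\|\nabla v\|_0^2\le Ca(v,v)$. If $v$ has zero momentum, then $\|Ev\|_1\le C\|\nabla v\|_0$.

{\rm(ii)} For every field $d\in L^2$ of mean zero there is a velocity $v_d$ of zero momentum with $\dv v_d=d$, $\|\nabla v_d\|_0\le C\|d\|_0$ and $\|Ev_d\|_0\le C\|d\|_*\le C\|d\|_0$.

{\rm(iii)} There is a linear map $R$, from surface functions $\psi$ with $\int_\Gamma\psi=0$ on each drop to divergence-free fields, such that $BR\psi=\psi$ and $\|R\psi\|_1\le C|\psi|_{1/2}$.

{\rm(iv)} If $\theta\in L^\infty$ is the gradient of a velocity and $A=\cof(I+\theta)$, then
\[
(A:\nabla w,q)=-(A^TEw,\nabla_*q).
\]
\end{lemma}

\begin{proof}
For $\e>0$, (i) and (ii) follow from Fourier series on $\T^3$, with $v_d=\nabla\Delta^{-1}d$ plus a constant. For $\e=0$ we argue separately on $V$ in the variable $x$ and on $v'$ in the variable $y$; their gradients are orthogonal. In (ii), $V$ is built from $\int_Qd\,dy$ and $v'$ from the remainder.

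For (iii), extend $\psi N$ to an $H^1$ function that vanishes near $\partial Q$ and on a ball containing the support of $\varphi$. Then remove its divergence on each side of $\Gamma$, outside that ball, by Bogovskii's theorem.

For $\e>0$, (iv) is the Piola identity $\dv A=0$. For $\e=0$, the matrix $A$ is periodic and divergence-free in $y$. Its mean is the cofactor matrix of $I+\int_Q\theta\,dy$, which is a gradient in $x$. The Piola identity in $x$ then gives (iv).
\end{proof}

We next introduce regularity with respect to the label $x$. The characters of $\Lambda_\e$ are $e^{2\pi i\xi\cdot x}$, where $\xi\in\Z^3\cap(-\frac1{2\e},\frac1{2\e}]^3$ for $\e>0$ and $\xi\in\Z^3$ for $\e=0$. Let $J$ be the Fourier multiplier $1+|\xi|^2$ in $x$. It is self-adjoint, it maps fields to fields, and it commutes with $\nabla$, $\nabla_*$, $E$, $B$ and multiplication by $\rho$ and $\mu$. We define
\[
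\|q\|_{\cH^r}=\|Jq\|_r,\qquad\|h\|_{\cH^r(\Gamma)}=|Jh|_r .
\]

\begin{lemma}\label{product}
We have $\sup_x\|q(x,\cdot)\|_{H^r}\le C\|q\|_{\cH^r}$. A bounded product $H^{r_1}\times H^{r_2}\to H^{r_3}$ in the variable $y$ induces a product $\cH^{r_1}\times\cH^{r_2}\to\cH^{r_3}$ that is bounded uniformly in $\e$. The same holds on $\Gamma$. In particular,
\[
\cH^{7/4}\cdot\cH^r\subset\cH^r\ \ (0\le r\le\tfrac74),\qquad\cH^{7/8}\cdot\cH^1\subset\cH^0,
\]
and $\cH^{5/4}(\Gamma)\cdot\cH^r(\Gamma)\subset\cH^r(\Gamma)$ for $0\le r\le\frac54$.
\end{lemma}

\begin{proof}
Since $\sum_{\Z^3}(1+|\xi|^2)^{-2}<\infty$, the $H^r$ norms of the Fourier coefficients of $q$ have sum at most $C\|q\|_{\cH^r}$. The weight of a sum of two frequencies, reduced modulo $\e^{-1}\Z^3$ if $\e>0$, is at most twice the sum of their weights. Now apply Young's inequality for convolutions.
\end{proof}

Let $\gamma=1$ in Case I and $\gamma=-\gamma_0$ in Case II, where $\gamma_0>0$ will be fixed in Theorem \ref{linear}. We write $H^s_t\cH^r$ for the space of functions $q$ on the time axis with $e^{-\gamma t}q\in H^s(\R;\cH^r)$, and $L^2_t\cH^r$ when $s=0$.

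\begin{definition}\label{X}
$\X$ is the space of triples $U=(v,p,h)$, with $v$ of zero momentum, $p$ of mean zero and $h=\Pi h$, such that
\begin{gather*}
\nabla v\in H^{7/8}_t\cH^0\cap L^2_t\cH^{7/4},\qquad Ev\in H^{11/8}_t\cH^0,\qquad
h\in H^1_t\cH^{1/4}(\Gamma)\cap L^2_t\cH^{5/4}(\Gamma),\\
p\in L^2_t\cH^{7/4},\qquad p=p_1+p_2\ \text{ with }\ p_1\in H^{7/8}_t\cH^0,\quad\nabla_*p_2\in H^{3/8}_t\cH^0 .
\end{gather*}
It has the natural norm, with an infimum over the decompositions of $p$. The subspace $\X_+$ consists of the elements that vanish for $t<0$.

Fix $\kappa\in C_c^\infty(\R)$ with $\kappa(0)=1$. A solution of {\rm(\ref{nsl})} on $[0,T]$ is \emph{of class $\X$} if it is the restriction of some $U\in\kappa U_0+\X_+$.
\end{definition}

By interpolation,
\begin{equation}\label{interp}
\|\nabla v\|_{H^{7/16}_t\cH^{7/8}}+\|Ev\|_{H^{7/8}_t\cH^1}+\|Ev\|_{H^{9/16}_t\cH^{13/8}}\le C\|U\|_\X .
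\end{equation}

\section{The main theorem}

\begin{theorem}\label{main}
Let $\omega$, $\rho$, $\mu$ and $\sigma$ be as in the introduction. Let $f\in C^\infty(\T^3;\R^3)$ have mean zero, and let the initial data be given by {\rm(\ref{data})}.

\emph{Existence.} There are $T>0$ and $C$, independent of $\e$, such that for every $\e\ge0$ problem {\rm(\ref{nsl})} has a solution $U^\e=(v^\e,p^\e,h^\e)$ of class $\X$ on $[0,T]$, with
\[
\|U^\e\|_\X\le C,\qquad|\nabla\eta^\e-I|\le\tfrac12 .
\]
For $\e>0$ it gives a solution of {\rm(\ref{ns})} whose drops stay at mutual distance at least $\e/C$. For $\e=0$ it gives a solution of {\rm(\ref{limit})}.

\emph{Uniqueness.} For every $\e\ge0$, any solution of class $\X$ on an interval $[0,T']\subset[0,T]$ coincides there with $U^\e$.

\emph{Convergence.} As $\e\to0$, we have $u^\e\to u$ and $X^\e\to X$ uniformly on $[0,T]\times\T^3$, and
\begin{equation}\label{conv}
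\sup_{0\le t\le T}\ \sup_{\Lambda_\e\times Q}|\nabla\eta^\e-\nabla\eta^0|
+\int_0^T\sup_{\Lambda_\e\times Q}|\nabla v^\e-\nabla v^0|^2\,dt\longrightarrow0 .
\end{equation}

\emph{Global solutions.} Suppose that $\omega$ is a ball. There are $\delta,\gamma_0>0$, independent of $\e$, such that if $\|f\|_{H^3}\le\delta$, then all of the above holds on $[0,\infty)$, in the formulation of Case II, and
\[
\|Ev^\e(t)\|_{L^\infty}+\|h^\e(t)\|_{\cH^{1/4}(\Gamma)}\le Ce^{-\gamma_0t}\|f\|_{H^3}.
\]
\end{theorem}

\begin{remark}
By {\rm(\ref{conv})}, the drop with label $x$, magnified by $1/\e$ and translated, is close to $\omega(t,x)$ in $C^1$, uniformly over all the drops. The static results \cite{LV,DG} identify the effective response of a given configuration. Here the configuration is itself determined in the limit. Unlike in \cite{HS,Du}, the volume fraction is not small.
\end{remark}

\begin{remark}
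Every smooth divergence-free $u(0)$ of mean zero is the limit of data of the form {\rm(\ref{data})}. Indeed, take $\e=0$ and $V=u(0)$, and solve {\rm(\ref{data})} for periodic test functions. The solution is an affine function of $\nabla V(x)$. The left side of {\rm(\ref{data})} then equals $\int\Sigma_0:\nabla(Ew)\,dx$ for a smooth matrix $\Sigma_0(x)$, and we take $f=-\dv\Sigma_0$. Some preparation is needed in the class $\X$, because $u(0)$ itself generally violates the tangential stress condition on the drops.
\end{remark}

\begin{remark}
The limit fluid is not Newtonian. Linearize {\rm(\ref{limit})} about spherical drops at rest, and impose a rate of strain $e^{\lambda t}S$, where $\lambda>0$ and $S\ne0$ is symmetric and trace-free. The resulting stress, contracted with $S$, is $e^{\lambda t}m(\lambda)$, where
\[
m(\lambda)=\min\big\{a(v,v)+\lambda^{-1}(K\Pi Bv,\Pi Bv)_\Gamma:\ v-Sy\text{ periodic},\ \dv v=0\big\}.
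\]
If the two viscosities are equal, $a(v,v)$ is minimized only by $v=Sy$, up to a constant, and for this field $\Pi Bv=r_0\,SN\cdot N\ne0$. Hence $m(\lambda)>\lim_{\lambda'\to\infty}m(\lambda')$, so the viscosity depends on the frequency.
\end{remark}

\begin{remark}
The theorem does not cover random configurations or unprepared velocities, and it gives no rate of convergence. For large data, we do not prove that the convergence persists on the whole lifespan of the solution of {\rm(\ref{limit})}.
\end{remark}

\section{The basic linear problem}

We write $LU=(F,d,b)$ for the system
\begin{subequations}\label{lin}
\begin{align}
(\rho Ev_t,Ew)+a(v,w)-(p,\dv w)+(h,Bw)_\Gamma&=F(w)\quad\text{for all }w,\\
\dv v&=d,\\
h_t-K\Pi Bv&=b .
\end{align}
\end{subequations}
Throughout, $F$ is an antilinear functional that vanishes on constant velocities, $d$ has mean zero, and $b=\Pi b$.

For $\lambda\in\mathbb C$ let $\la=1+|\lambda|$ and
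\[
\|w\|_\lambda=\|\nabla w\|_0+\la^{1/2}\|Ew\|_0 .
\]
Let $\|F\|'_\lambda$ be the dual norm, and let $\|p\|'_\lambda$ be the dual norm of $w\mapsto(p,\dv w)$. The regularity of $F$ at the scale of a drop is measured by
\[
[F]_r=\inf\big(\|F_0\|_{r-1}^2+\|F_1\|_r^2+|F_2|_{r-1/2}^2\big)^{1/2},\qquad 1\le r\le2,
\]
where the infimum is over the representations $F(w)=(F_0,w)+(F_1,\nabla w)+(F_2,w)_\Gamma$ that hold for all fields $w$. We put
\begin{align*}
\cS_\lambda(v,p,h)&=\la^{7/8}\big(\|v\|_\lambda+\|p\|'_\lambda\big)+\|\nabla v\|_{7/4}+\|p\|_{7/4}+|h|_{5/4}+\la|h|_{1/4},\\
\cD_\lambda(F,d,b)&=\la^{7/8}\big(\|F\|'_\lambda+\|d\|_0+\la^{1/2}\|d\|_*\big)+[F]_{7/4}+\|d\|_{7/4}+|b|_{1/4}.
\end{align*}
Let a hat denote the two-sided Laplace transform in time, and let $(JF)(w)=F(Jw)$. The space of data $\Y$ is defined by the norm
\[
\|(F,d,b)\|_\Y^2=\int_{\re\lambda=\gamma}\cD_\lambda(J\hat F,J\hat d,J\hat b)^2\,|d\lambda| .
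\]

\begin{theorem}\label{linear}
There are $\gamma_0\in(0,1)$ and $C$, independent of $\e\ge0$, such that in both cases $L:\X\to\Y$ is an isomorphism and
\[
\|U\|_\X\le C\|LU\|_\Y .
\]
If $LU$ vanishes for $t<t_0$, then so does $U$.
\end{theorem}

\section{Proof of Theorem \ref{linear}}

We study the stationary problem
\begin{subequations}\label{res}
\begin{align}
\zeta(\rho Ev,Ew)+a(v,w)-(p,\dv w)+(h,Bw)_\Gamma&=F(w)\quad\text{for all }w,\label{res.a}\\
\dv v&=d,\label{res.b}\\
\lambda h-K\Pi Bv&=b .\label{res.c}
\end{align}
\end{subequations}
For $\zeta=\lambda$ this is the Laplace transform of (\ref{lin}). We shall also need $\zeta=0$. A \emph{weak solution} is a solution with $\|\nabla v\|_0+\|p\|_0+|h|_{-1/2}<\infty$.

\subsection{Weak solutions}

\begin{lemma}\label{weak}
Given $\lambda_0\ge1$, there are $\gamma_0>0$ and $C$ with the following property. Let $|\zeta|\le\lambda_0$ and $\re\zeta\ge-\gamma_0$. Let $\re\lambda\ge1$ in Case I, and $\re\lambda\ge-\gamma_0$ in Case II. If
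\[
D:=\|F\|'_0+\|d\|_0+|b|_{-3/2}<\infty,
\]
then {\rm(\ref{res})} has a unique weak solution, and $\|\nabla v\|_0+\|p\|_0+|h|_{-1/2}\le CD$.
\end{lemma}

\begin{proof}
Replacing $v$ by $v-v_d$, we may assume that $d=0$. Take $w=v$ in (\ref{res.a}) and use $\Pi Bv=K^{-1}(\lambda h-b)$. We obtain the following form of (\ref{work}):
\begin{equation}\label{energy}
\zeta(\rho Ev,Ev)+a(v,v)+\bar\lambda(h,K^{-1}h)_\Gamma=F(v)+(h,K^{-1}b)_\Gamma .
\end{equation}
Next take $w=R\psi$ in (\ref{res.a}). The pressure term vanishes, so $h$, less its mean on each drop, is bounded in $|\cdot|_{-1/2}$ by $C(\|\nabla v\|_0+D)$. In Case II these means are zero. In Case I they are controlled by (\ref{res.c}), because $|\lambda|\ge1$. Hence
\begin{equation}\label{hbound}
|h|_{-1/2}\le C(\|\nabla v\|_0+D).
\end{equation}
The real part of (\ref{energy}), Lemma \ref{basic}(i) and (\ref{hbound}) give
\[
\|\nabla v\|_0^2\le CD(\|\nabla v\|_0+D)+C\gamma_0(\|\nabla v\|_0+D)^2 .
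\]
For small $\gamma_0$ this bounds $v$ and $h$. Taking $w=v_p$ bounds $p$.

By the method of continuity, it suffices to prove existence for $\zeta=0$ and $\lambda=1$. By the estimate and density, we may assume that $d=0$ and $|b|_0<\infty$. Apply the Lax-Milgram theorem to the form
\[
a(v,w)+(K\Pi Bv,\Pi Bw)_\Gamma
\]
on divergence-free velocities of zero momentum with $|\Pi Bv|_1<\infty$, with right side $F(w)-(b,Bw)_\Gamma$. Put $h=K\Pi Bv+b$. The test functions $R\psi$ with $|\psi|_1<\infty$ show that $|h|_{-1/2}<\infty$. Every divergence-free $w$ is the sum of $w-RBw$, which lies in the kernel of $B$, and $RBw$, which is a limit of such test functions. So the equation holds for all divergence-free $w$. Since the divergence is onto by Lemma \ref{basic}(ii), there is a Lagrange multiplier $p$.
\end{proof}

\subsection{The pressure and the inertial term}

For large $|\zeta|$ the $L^2$ norm of the pressure is not controlled by the energy. The following decomposition replaces it.

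\begin{lemma}\label{pressure}
For $p$ of mean zero, $\|p\|'_\lambda$ is uniformly equivalent to
\[
\inf_{p=p_1+p_2}\big(\|p_1\|_0+\la^{-1/2}\|\nabla_*p_2\|_0\big).
\]
In particular, $\|p\|_0\le C\la^{1/2}\|p\|'_\lambda$.
\end{lemma}

\begin{proof}
Lemma \ref{basic}(iv) with $\theta=0$ bounds $\|p\|'_\lambda$ by the infimum. For the converse, let $p_2$ be the orthogonal projection of $p$ onto the span of the fields $e^{2\pi i\xi\cdot(x+\e y)}$ with $\xi\in\Z^3$ and $0<|\xi|^2\le\la$, and let $p_1=p-p_2$.

For $d=p_1$ we have $\|d\|_*\le C\la^{-1/2}\|d\|_0$, so $\|v_d\|_\lambda\le C\|p_1\|_0$. Testing with $v_d$ gives $\|p_1\|_0\le C\|p\|_\lambda'$. Next let $d$ be obtained from $p_2$ by multiplying its coefficients by $4\pi^2|\xi|^2$. Then $(p,d)=(\nabla_*p_2,\nabla_*p_2)$ and $\|v_d\|_\lambda\le C\la^{1/2}\|\nabla_*p_2\|_0$. This gives the bound on $p_2$. The last assertion follows from Poincar\'e's inequality.
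\end{proof}

\begin{lemma}\label{macro}
There is $\gamma_1\in(0,1)$ such that weak solutions of {\rm(\ref{res})} with $\zeta=\lambda$ and $\re\lambda\ge-\gamma_1$ satisfy
\[
\|v\|_\lambda+\|p\|'_\lambda\le C\big(\|F\|'_\lambda+\|d\|_0+\la^{1/2}\|d\|_*+|h|_{-1/2}\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(ii), $\|v_d\|_\lambda$ is bounded by the right side, so we may assume that $d=0$. For small $\gamma_1$, Lemma \ref{basic}(i) gives
\[
\|v\|_\lambda^2\le C\,|\lambda(\rho Ev,Ev)+a(v,v)| .
\]
Take $w=v$ in (\ref{res.a}) to bound $v$. The same equation then bounds $\|p\|'_\lambda$.
\end{proof}

\subsection{Regularity for a fixed number of drops}

When $\e=\frac13$, fields are functions of $y$ on the fixed torus $\R^3/3\Z^3$, which contains $27$ drops.

\begin{lemma}\label{cell}
Let $\e=\frac13$, $\zeta=0$, $\re\lambda\ge1$ and $1\le r\le2$. In Case I, the weak solution of {\rm(\ref{res})} satisfies
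\[
\|\nabla v\|_r+\|p\|_r+|h|_{r-1/2}+|\lambda|\,|h|_{r-3/2}\le C\big([F]_r+\|d\|_r+|b|_{r-3/2}\big),
\]
with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth vector field on the torus that is tangent to the interfaces, and let $\Phi_\tau$ be its flow, which preserves each phase. The triple $(v,p,h)\circ\Phi_\tau$ solves a system of the form (\ref{res}) with transported data. Its piecewise smooth coefficients differ from the original ones by $O(\tau)$. The term $\lambda h$ is carried into itself, so these errors do not involve $\lambda$.

We apply Lemma \ref{weak} to the difference quotients in $\tau$, after normalizing their momentum and mean pressure. When $r=1$, the $Z$-derivatives of $F$, $d$ and $b$ are admissible data in that lemma. Hence $(Zv,Zp,Zh)$ is a weak solution, bounded by the right side of the asserted estimate. Its data are the $Z$-derivatives of $(F,d,b)$ plus commutators. The commutators are expressions in $(v,p,h)$ of the same order as those in (\ref{res}), with piecewise smooth coefficients and without $\lambda$. When $r=2$ we can therefore repeat the argument with a second vector field.

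Finitely many such vector fields span the tangent planes of the interfaces. For $r=1,2$ we have thus bounded $|v|_{r+1/2}$ and $|h|_{r-1/2}$. In each phase, $(v,p)$ solves a Stokes system with constant viscosity and right side
\[
F_0-\dv F_1+\mu\nabla d+\varphi\int_\Gamma hN ,
\]
where the last term is present in each drop. Then (\ref{catt}) bounds $\|\nabla v\|_r+\|p\|_r$.

The solution is a linear function of $(F_0,F_1,F_2,d,b)$. We extend it to all such data by subtracting from $F_0$ and $d$ the constants that restore the two compatibility conditions. Interpolation then gives the bounds for $1<r<2$. Finally, (\ref{res.c}) bounds $\lambda h$.
\end{proof}

\subsection{Regularity for an arbitrary number of drops}

\begin{lemma}\label{micro}
Let $\e\ge0$, $\zeta=\lambda$, $\re\lambda\ge-1$ and $r\in\{1,\frac74\}$. In both cases, weak solutions of {\rm(\ref{res})} satisfy
\begin{multline*}
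\|\nabla v\|_r+\|p\|_r+|h|_{r-1/2}+\la|h|_{r-3/2}\le C\big([F]_r+\|d\|_r+|b|_{r-3/2}\big)\\
+C\big(|\lambda|\,\|Ev\|_{r-1}+\|\nabla v\|_{r-1}+\|p\|_{r-1}+|h|_{r-3/2}\big).
\end{multline*}
\end{lemma}

\begin{proof}
Since fields may be used as test functions, for almost every $x$ equation (\ref{res.a}) holds for test functions of $y$ that are supported in $O$. Let $\chi\in C_c^\infty(O)$ equal one near $\overline Q$. Fix $x$, and extend $(\chi v^\circ,\chi p,h)$ by zero to the torus $\R^3/3\Z^3$. Up to constants added to its first two components, this triple is a weak solution of the problem in Lemma \ref{cell}, with $\lambda+2$ in place of $\lambda$. The data of that problem are as follows.

The divergence is $\chi d+\nabla\chi\cdot v^\circ$. The functional is $w\mapsto F(\chi w)$, plus a term of the type $F_1$ equal to $\mu(v^\circ\otimes\nabla\chi+\nabla\chi\otimes v^\circ)$, plus a term of the type $F_0$ equal to
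\[
-\e\lambda\rho\chi Ev-(\mu\Def v-pI)\nabla\chi .
\]
On the central drop $B(\chi v^\circ)=Bv$, and the right side of the third equation is
\[
b+2h+\big(K\Pi-\sigma(1-\Delta_\Gamma)\big)Bv .
\]
The operator in parentheses has order zero. On the other $26$ drops the right side is zero.

Apply Lemma \ref{cell}, square, and integrate over $x\in\Lambda_\e$. The terms in $v^\circ$ are bounded by Poincar\'e's inequality. This gives the estimate with $O$ replaced on the left by a smaller cube containing $\overline Q$, and the two norms are equivalent.
\end{proof}

\subsection{Proof of the a priori estimate}

Let $\zeta=\lambda$ and $\re\lambda\ge-\gamma_1$, and consider a weak solution with $\cD_\lambda<\infty$. Interpolation and Lemma \ref{basic}(i) give
\begin{equation}\label{inertia}
|\lambda|\,\|Ev\|_{3/4}\le C|\lambda|\,\|Ev\|_0^{1/4}\|\nabla v\|_0^{3/4}\le C\la^{7/8}\|v\|_\lambda .
\end{equation}
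This inequality is the reason for the exponent $\frac78$. Apply Lemma \ref{micro} with $r=1$ and then with $r=\frac74$. Use (\ref{inertia}) and Lemmas \ref{pressure} and \ref{macro} for the terms on the right. We find that $\cS_\lambda$ is finite and
\begin{equation}\label{combined}
\cS_\lambda\le C\big(\cD_\lambda+\la^{7/8}|h|_{-1/2}\big).
\end{equation}
The last term is at most $C\la^{-1/8}\cS_\lambda$, so it can be absorbed when $|\lambda|$ exceeds some $\lambda_0$ independent of $\e$. For $|\lambda|\le\lambda_0$, it is bounded by $C\cD_\lambda$ by Lemma \ref{weak}. We fix $\gamma_0\le\gamma_1$ as in that lemma, and obtain
\begin{equation}\label{resolvent}
\cS_\lambda\le C\cD_\lambda\qquad\text{for }\re\lambda\ge\gamma .
\end{equation}

The reverse inequality follows from (\ref{res}), the trace theorem and (\ref{inertia}). Thus (\ref{res}) defines a bounded operator $L_\lambda$ between two spaces that do not depend on $\lambda$ as sets, and $L_\lambda$ is affine in $\lambda$. It is onto for $\lambda=1$, by Lemma \ref{weak} and (\ref{combined}). By (\ref{resolvent}) and the method of continuity, it is invertible for $\re\lambda\ge\gamma$. Its inverse is holomorphic there and grows at most polynomially in $|\lambda|$.

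Finally, $L_\lambda$ commutes with translations in $x$, hence with $J$. By Plancherel's theorem and Lemma \ref{pressure}, $\|U\|_\X^2$ is uniformly equivalent to $\int_{\re\lambda=\gamma}\cS_\lambda(J\hat U)^2|d\lambda|$. So (\ref{resolvent}) shows that $L$ is an isomorphism with the stated bound. The assertion on supports follows from the Paley-Wiener theorem. \qed

\section{The fixed-point scheme for the nonlinear problem}

We begin with the initial data.

\begin{lemma}\label{initial}
Problem {\rm(\ref{data})} has a unique solution. Put $Y_0=-1_{\{t>0\}}L(\kappa U_0)$. Then
\[
\|\kappa U_0\|_\X+\|Y_0\|_\Y\le C\big(\|f\|_{H^3}+\|h_0\|_{H^{5/4}(\Gamma)}\big).
\]
\end{lemma}

\begin{proof}
The field $f(x+\e y)$ is bounded in $\cH^1$ by $C\|f\|_{H^3}$, and $Jh_0=h_0$. The proofs of Lemmas \ref{weak}, \ref{cell} and \ref{micro} remain valid when the unknown $h$ and equation (\ref{res.c}) are deleted. They are then the usual estimates for the Stokes transmission problem. We apply them with $\zeta=0$, with $(h_0,Bw)_\Gamma$ included in the data, and commute with $J$. This bounds $\nabla v_0$ and $p_0$ in $\cH^{7/4}$, and hence $\kappa U_0$ in $\X$.

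By (\ref{data}), the three components of $L(\kappa U_0)$ are
\[
w\mapsto\big(\kappa'\rho Ev_0+\kappa f(x+\e y),Ew\big),\qquad0,\qquad\kappa'h_0-\kappa K\Pi Bv_0 .
\]
A functional $(F_0,Ew)$ is controlled in $\Y$ by the norm of $F_0$ in $H^{3/8}_t\cH^0\cap L^2_t\cH^{3/4}$. Multiplication by $1_{\{t>0\}}$ is bounded on $H^{3/8}(\R)$, since $\frac38<\frac12$. The bound on $Y_0$ follows.
\end{proof}

Let $0<T\le1$ in Case I and $T=\infty$ in Case II. Given $U\in\X$, set
\begin{equation}\label{theta}
\theta(t)=\int_0^{\max(0,\min(t,\,2T-t))}\nabla v\,dt',\qquad\nabla\eta=I+\theta,\qquad A=\cof\nabla\eta .
\end{equation}
This agrees with (\ref{nsl.b}) on $[0,T]$. At each time, $\theta$ is the gradient of a velocity. We measure it in the unweighted norm
\[
\|\theta\|_\cM=\|\theta\|_{L^\infty(\R;\cH^{7/4})}+[\theta]_{\dot H^{7/8}(\R;\cH^{7/4})}+\|\theta_t\|_{H^{3/8}(\R;\cH^{7/8})} .
\]

\begin{lemma}\label{thetalemma}
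We have $\|\theta\|_\cM\le CT^{1/16}\|U\|_\X$ in Case I, and $\|\theta\|_\cM\le C\|U\|_\X$ in Case II.
\end{lemma}

\begin{proof}
In Case I, $\theta$ is supported in $[0,2T]$, and $\theta_t$ consists of $1_{[0,T]}\nabla v$ and its odd reflection about $T$. With values in $\cH^{7/4}$, the norms of $\theta_t$ in $L^2$, of $\theta$ in $L^\infty$ and of $\theta$ in $L^2$ are at most $C\|U\|_\X$ times $1$, $T^{1/2}$ and $T$, respectively. Interpolation gives the factor $T^{1/8}$ for the second term of $\|\theta\|_\cM$.

For the third term, multiplication by $1_{[0,T]}$ is uniformly bounded on $H^{7/16}(\R)$. It maps this space to $L^2$ with norm at most $CT^{7/16}$, because $H^{7/16}\subset L^{16}$. Hence it maps $H^{7/16}$ to $H^{3/8}$ with norm at most $CT^{1/16}$. Now use (\ref{interp}).

In Case II, $\theta_t=1_{\{t>0\}}\nabla v$. The exponential weight bounds it in $L^1\cap L^2(\R;\cH^{7/4})$, which controls the first two terms. The third is bounded by (\ref{interp}).
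\end{proof}

Let $H'(\eta)$ be the derivative of (\ref{H}). In Case II we have $\sigma H'(\Id)v=KBv$. In Case I, $\sigma H'(\Id)v-KBv$ is a tangential differential operator of first order applied to $v^\circ$. We differentiate the relation $h=\sigma\Pi H(\eta)$ in time. Then (\ref{nsl}) takes the form
\[
LU=\cN(U):=\cN_1(\theta)U+\cN_2U\qquad\text{on }(0,T),
\]
with $v(0)=v_0$ and $h(0)=h_0$. Here $\cN_1(\theta)U=(F,d,b)$ is given by
\begin{align*}
F(w)={}&-\big(\mu(\nabla vA^T+A\nabla v^T)A-\mu\Def v,\nabla w\big)+\big(p(A-I),\nabla w\big)\\
&-\big(h(A-I)N+(\ell\cdot N)AN,w^\circ\big)_\Gamma,\\
d={}&-(A-I):\nabla v,\\
b={}&\sigma\Pi\big(H'(\eta)-H'(\Id)\big)v .
\end{align*}
The operator $\cN_2$ is zero in Case II, and in Case I it is
\[
\cN_2U=\big(0,\,0,\,1_{[0,T]}(\sigma H'(\Id)v-KBv)\big).
\]
Note that $\cN(U)$ vanishes for $t<0$.

\begin{lemma}\label{nonlinear}
There is $c_0>0$, independent of $\e$, such that for $\theta$ and $\tilde\theta$ of the form {\rm(\ref{theta})} with $\|\theta\|_\cM,\|\tilde\theta\|_\cM\le c_0$,
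\[
\|\cN_1(\theta)U-\cN_1(\tilde\theta)U\|_\Y\le C\|\theta-\tilde\theta\|_\cM\|U\|_\X .
\]
Moreover, $\cN_1(0)=0$, and in Case I we have $\|\cN_2U\|_\Y\le CT^{2/7}\|U\|_\X$.
\end{lemma}

\begin{proof}
We use the following rule, for any of the products in Lemma \ref{product}:
\begin{equation}\label{rule}
\|\phi q\|_{H^s(\R)}\le C\big(\|\phi\|_{L^\infty(\R)}+[\phi]_{\dot H^{7/8}(\R)}\big)\|q\|_{H^s(\R)},\qquad0\le s\le\tfrac78 .
\end{equation}
For $s=\frac78$ it follows from the characterization by differences and $H^{7/8}\subset L^\infty$. For $s=0$ it is clear, and the other values follow by interpolation. The weight $e^{-\gamma t}$ will always be placed on the factor that comes from $U$.

In particular, $L^\infty\cap\dot H^{7/8}$ with values in $\cH^{7/4}$ or $\cH^{5/4}(\Gamma)$ is a Banach algebra, uniformly in $\e$. The quantities $A$, $n$, $g^{\alpha\beta}$ and the inverse matrix in (\ref{ell}) are convergent power series in $\theta$ with smooth coefficients. For small $c_0$ they are therefore Lipschitz functions of $\theta$ in these algebras. We estimate $\cN_1(\theta)U$ by $C\|\theta\|_\cM\|U\|_\X$. The difference is estimated by the same steps, with $A-I$ replaced by $A-\tilde A$, and likewise for the other coefficients.

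\smallskip
{\bf 1. The viscous term.} It has the form $(F_1,\nabla w)$. By (\ref{rule}), $F_1$ is bounded in $H^{7/8}_t\cH^0\cap L^2_t\cH^{7/4}$, which controls its norm in $\Y$.

\smallskip
{\bf 2. The pressure term.} The bound on $p(A-I)$ in $L^2_t\cH^{7/4}$ controls the part $[F]_{7/4}$ of the norm. For the part $\|F\|'_\lambda$, we decompose $p$ as in Definition \ref{X} and use Lemma \ref{basic}(iv):
\[
\big(p(A-I),\nabla w\big)=\big(p_1(A-I),\nabla w\big)-\big((A-I)\nabla_*p_2,Ew\big).
\]
By (\ref{rule}), $p_1(A-I)$ is bounded in $H^{7/8}_t\cH^0$ and $(A-I)\nabla_*p_2$ in $H^{3/8}_t\cH^0$. These are the required bounds. No derivative falls on the oscillating matrix $A$.

\smallskip
{\bf 3. The surface force.} Since $h\in H^{7/8}_t\cH^0(\Gamma)\cap L^2_t\cH^{5/4}(\Gamma)$, the rule (\ref{rule}) and formula (\ref{ell}) bound $h(A-I)N+(\ell\cdot N)AN$ in the same space. This suffices, because $|w^\circ|_0\le C\|\nabla w\|_0$.

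\smallskip
{\bf 4. The divergence.} As in Step 1, $d$ is bounded in $H^{7/8}_t\cH^0\cap L^2_t\cH^{7/4}$. By Lemma \ref{basic}(iv), $(d,q)=(\phi,\nabla_*q)$ with $\phi=(A-I)^TEv$. It remains to bound $\phi$ in $H^{11/8}_t\cH^0$. It is bounded in $L^2_t\cH^0$, and
\[
\phi_t=(A-I)^TEv_t+A_t^TEv .
\]
The first term is bounded in $H^{3/8}_t\cH^0$ by (\ref{rule}). Since $A$ is quadratic in $\theta$, the same rule bounds $A_t$ in $H^{3/8}(\R;\cH^{7/8})$. By (\ref{interp}), $Ev$ is bounded in $H^{7/8}_t\cH^1$. A last use of (\ref{rule}), with the product $\cH^{7/8}\cdot\cH^1\subset\cH^0$, bounds the second term.

\smallskip
{\bf 5. The curvature.} By (\ref{H}),
\[
H'(\eta)v=-g^{\alpha\beta}\,n\cdot\partial_\alpha\partial_\beta v+\mathcal R(\partial\eta)[\partial^2\eta,\partial v],
\]
where $\partial$ denotes tangential derivatives and $\mathcal R(\partial\eta)$ is a bilinear form that is analytic in $\partial\eta$. The trace theorem bounds $\partial\eta-\partial\Id$ in $L^\infty(\R;\cH^{5/4}(\Gamma))$ and $\partial v$ in $L^2_t\cH^{5/4}(\Gamma)$. Each term contains exactly one second derivative, which lies in $\cH^{1/4}(\Gamma)$. By Lemma \ref{product}, $b$ is bounded in $L^2_t\cH^{1/4}(\Gamma)$, and nothing more is required of it in $\Y$.

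Finally, in Case I,
\[
\|\sigma H'(\Id)v-KBv\|_{\cH^{1/4}(\Gamma)}\le C\|\nabla v\|_{\cH^{3/4}}\le C\|\nabla v\|_{\cH^0}^{4/7}\|\nabla v\|_{\cH^{7/4}}^{3/7}.
\]
The first factor is bounded on $[0,T]$. H\"older's inequality gives the estimate of $\cN_2$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Existence}

By Lemma \ref{initial} and Theorem \ref{linear}, there is $R_0>0$, independent of $\e$, with
\[
\|\kappa U_0\|_\X+\|L^{-1}Y_0\|_\X\le R_0 .
\]
In Case II we have $h_0=0$, and we may take $R_0=C\delta$. By Lemmas \ref{thetalemma} and \ref{nonlinear}, on the ball $\|U\|_\X\le4R_0$ the map $L^{-1}\cN$ has Lipschitz constant at most $C(T^{1/16}R_0+T^{2/7})$ in Case I, and at most $CR_0$ in Case II, provided that $\|\theta\|_\cM\le c_0$ there. Choose $T$, or $\delta$, so small that this proviso holds, that $|\theta|\le\frac12$, and that the Lipschitz constant is at most $\frac14$. The choice does not depend on $\e$.

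The map
\[
\tilde U\mapsto L^{-1}\big(Y_0+\cN(\kappa U_0+\tilde U)\big)
\]
is then a contraction of the ball of radius $2R_0$ in $\X_+$. Let $\tilde U$ be its fixed point, and put $U^\e=\kappa U_0+\tilde U$. Then $LU^\e=\cN(U^\e)$ for $t>0$. The components $v$ and $h$ are continuous in time, so they take the values $v_0$ and $h_0$ at $t=0$. Integrating the third equation gives $h=\sigma\Pi H(\eta)$ on $[0,T]$. Hence $U^\e$ solves (\ref{nsl}).

Since $\partial_t\det\nabla\eta=A:\nabla v=0$, we have $\det\nabla\eta=1$. For $\e>0$, the map $X^\e(t)$ is Lipschitz with $|\nabla X^\e-I|\le\frac12$. It is therefore a bi-Lipschitz homeomorphism of $\T^3$, and distances between drops shrink at most by a factor of two. In each phase it is of class $C^1$ up to the boundary. Changing variables in (\ref{nsl}) gives (\ref{ns}).

In Case II the contraction also gives $\|U^\e\|_\X\le C\|f\|_{H^3}$. The stated decay follows from (\ref{interp}), Lemma \ref{product} and the Sobolev embedding in time.

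\subsection{Uniqueness}

Let $U'$ be another solution of class $\X$ on $[0,T']$, and let $W=U'-U^\e\in\X_+$. Suppose that $W$ vanishes for $t<t_0$, where $0\le t_0<T'$. For $t_0<t_1\le T'$ put
\[
\|W\|_{t_1}=\inf\{\|W'\|_\X:\ W'=W\text{ for }t<t_1\}.
\]
One competitor is $W-W(\cdot-t_1+t_0)$. Translations are continuous on $\X$, so $\|W\|_{t_1}<R_0$ when $t_1$ is close to $t_0$.

Let $W'$ be any competitor with $\|W'\|_\X<R_0$, and put
\[
W''=L^{-1}\big(\cN(U^\e+W')-\cN(U^\e)\big).
\]
Then $\|W''\|_\X\le\frac14\|W'\|_\X$. For $t\le T$, the value of $\cN(U)$ at time $t$ depends only on the past of $U$. Hence $LW''=LW$ for $t<t_1$, and Theorem \ref{linear} gives $W''=W$ for $t<t_1$. It follows that $\|W\|_{t_1}\le\frac14\|W\|_{t_1}$, so $W$ vanishes for $t<t_1$. The supremum of the admissible $t_0$ is therefore $T'$.

\subsection{Convergence}

For $\e>0$, extend each function of $x\in\Lambda_\e$ to $\T^3$ by its finite Fourier series. This embeds $\cH^r$ in $H^2(\T^3;H^r)$, uniformly in $\e$, and preserves the relation $q(x,y+k)=q(x+\e k,y)$. From any sequence $\e\to0$ we extract a subsequence along which $U_0^\e$, $U^\e$, and the two parts $p_1^\e$, $p_2^\e$ of the pressure converge weakly in the spaces in which they are bounded. Here we normalize $p_2^\e$ to have mean zero, and we represent a velocity $v$ by $Ev$ and $v^\circ$. The limits of fields are periodic in $y$.

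We first identify the structure of the limit. Suppose that $q^\e$ and $\e^{-1}\nabla q^\e$ are bounded. Then the limit $q$ does not depend on $y$, and
\[
\frac{q^\e(x,y+k)-q^\e(x,y)}{\e}=\frac{q^\e(x+\e k,y)-q^\e(x,y)}{\e}\longrightarrow k\cdot\nabla_xq
\]
in the sense of distributions. So the limit of $\e^{-1}(q^\e)^\circ$ is $\nabla_xq\cdot y$ plus a periodic function, and $\nabla_xq$ is the mean over $Q$ of the limit of $\e^{-1}\nabla q^\e$. We apply this to $q^\e=Ev^\e$ and to $q^\e=p_2^\e$. It shows that the limit $U=(v,p,h)$ belongs to the space $\X$ with $\e=0$. The same argument applies to the data. Thus $U\in\kappa U_0+\X_+$, where $U_0$ is the limit of $U^\e_0$.

Next we obtain strong convergence on bounded time intervals. The embedding of $H^2(\T^3;H^{7/4})$ in $C(\T^3;H^{13/8})$ is compact, and $\nabla v^\e$ has $\frac78$ of a time derivative. By the Aubin-Lions lemma,
\[
\nabla v^\e\to\nabla v\quad\text{in }L^2_{\rm loc}\big(\R;C(\T^3;H^{13/8})\big).
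\]
Hence $\nabla\eta^\e\to\nabla\eta$ in $C(\T^3;H^{13/8})$, locally uniformly in time. Since $H^{13/8}\subset L^\infty$, the matrices $A^\e$ converge uniformly. By (\ref{H}) and the trace theorem, $H(\eta^\e)\to H(\eta)$ in $L^2(\Gamma)$, uniformly in $x$ and locally uniformly in $t$. By (\ref{interp}) and the Arzel\`a-Ascoli theorem, $Ev^\e\to Ev$ uniformly on bounded time intervals.

Now let $W(x)$ and $w'(x,y)$ be smooth and periodic. In (\ref{data}) and (\ref{nsl.a}) we use the test function
\[
w^\e=\e^{-1}W(x+\e y)+w'(x+\e y,y),
\]
and in (\ref{nsl.a}) we also integrate against a smooth function of $t$. The functions $Ew^\e$, $\nabla w^\e$ and $(w^\e)^\circ$ converge uniformly to $Ew$, $\nabla w$ and $w^\circ$, where $w=\nabla W\,y+w'$. Such $w$ are dense among the velocities for $\e=0$. Every integrand is a product of one weakly convergent factor and uniformly convergent factors. The bounds in $H^2(\T^3)\subset C^{1/2}(\T^3)$ show that the averages over $\Lambda_\e$ differ from the integrals over $\T^3$ by quantities that tend to zero. We may therefore pass to the limit, and likewise in (\ref{nsl.b}) and (\ref{ell}).

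It follows that $U_0$ solves (\ref{data}) with $\e=0$, and that $U$ solves (\ref{nsl}) with $\e=0$. By uniqueness, $U=U^0$ on $[0,T]$, and the whole family converges. This proves (\ref{conv}) on bounded intervals.

Let $V=Ev^0$ and $X(t,x)=x+\int_0^tV$. Since $\nabla X=\int_Q\nabla\eta^0\,dy$ is continuous and within $\frac12$ of $I$, the map $X(t)$ is a $C^1$ diffeomorphism of $\T^3$. Define $u$ by $u(t,X(t,x))=V(t,x)$. The uniform convergence of $Ev^\e$ gives that of $X^\e$ and of $u^\e\circ X^\e$. Since $u$ is uniformly continuous, $u^\e\to u$ uniformly. In Case II, the contributions of $t>T_1$ to all these quantities are at most $Ce^{-\gamma_0T_1}$, uniformly in $\e$. The convergence therefore holds on $[0,\infty)$.

\subsection{The Eulerian form of the limit}\label{s:euler}

Let $\e=0$. In Case II, restore the constant $c$ to the pressure, so that the surface term of (\ref{nsl.a}) is $(\sigma H(\eta)AN,w^\circ)_\Gamma$. With $M=\nabla X$, the map $\eta-My$ is periodic in $y$, and $\det M=\int_Q\det\nabla\eta\,dy=1$. Hence $\dv u=0$. Put
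\[
\omega(t,x)=\eta(t,x,\omega),\qquad\mathsf u=v\circ\eta^{-1},\qquad\mathsf p=p\circ\eta^{-1}.
\]
These are defined up to a translation of $z$, which does not affect (\ref{limit}). Since $v-M_ty$ is periodic in $y$, the field $\mathsf u-M_tM^{-1}z$ is periodic with respect to $M\Z^3$. Taking periodic $w$ in (\ref{nsl.a}), for which $Ew=0$, we obtain (\ref{limit.b}).

Next take $w=\nabla W\,M^{-1}\eta$, which is a velocity with $Ew=W$. Its gradient with respect to $z$ is the constant matrix $\nabla W\,M^{-1}$. On a closed surface, $\int Hn\otimes z\,dS=\int(I-n\otimes n)\,dS$. Hence (\ref{nsl.a}) becomes
\[
\int_{\T^3}\Big(\bar\rho\,V_t\cdot W+\big((\tau-\bar pI)\circ X\big):\nabla W\,M^{-1}\Big)dx=0,
\]
where $\tau$ is given by (\ref{limit.c}) and $\bar p\circ X=\int_Qp\,dy$. This is the weak Lagrangian form of (\ref{limit.a}), and the proof of Theorem \ref{main} is complete. \qed

\end{document}
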